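\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\gr}{\mathbf{gr}}
\newcommand{\bS}{\mathbf S}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\ab}{\mathfrak a}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\Fa}{\mathfrak F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lo}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}

\newtheorem{thi}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
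\newtheorem{rem}[thm]{Remark}

\title{Hodge decomposition for the stable homology of automorphism groups of free groups with arbitrary bivariant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decompose the integral stable homology of the automorphism groups of free groups in terms of functor homology, with coefficients in an arbitrary bifunctor. No polynomiality is assumed. For analytic bifunctors the summands are Hochschild homology groups of the category of free groups, and we prove in full the conjecture of A.~Djament on bivariant coefficients. We also show that the decomposition cannot be extended to all coefficient systems of finite degree compatibly with long exact sequences.

The proofs combine Djament's results with the acyclicity of certain categories of factorizations and a general position argument in the bar resolution.
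\end{abstract}

\noindent\emph{MSC 2020:} 18A25, 18G15, 20F28, 20J06.

\noindent\emph{Keywords:} automorphisms of free groups, stable homology, functor homology, bifunctors, categories of factorizations.

\section*{Introduction}

Let $F_n$ be the free group on $x_1,\dots,x_n$. By a theorem of Galatius \cite{Gal}, the group $\Aut_\infty=\bigcup_n\Aut(F_n)$ has the homology of the infinite symmetric group $\Sy_\infty$. Djament \cite{D} expressed its homology with coefficients in a \emph{contravariant analytic} functor as a direct sum of functor homology groups, called the Hodge decomposition. He conjectured a comparison theorem that would extend this to analytic functors of both variances. In this article we remove both the restriction on the variance and the hypothesis of analyticity, and we prove the conjecture.

\subsubsection*{Homological computations}

We begin with two consequences, proved in Section~\ref{s-calc}. The first comes from permutation modules, which are not polynomial.

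\begin{thi}\label{i-stab}
Let $w_1,\dots,w_s\in F_m$, and let $p:F_m\to D$ be a surjection onto a free group, extended by $p(x_n)=1$ for $n>m$. Let $K$ be the smallest free factor of $F_m$ containing the $w_i$. Let $\Theta\subset\Aut(K)$ be the subgroup fixing the $w_i$ and $p|_K$, and let $\mathrm{St}\subset\Aut_\infty$ be the subgroup fixing the $w_i$ and $p$. Then
\[H_*(\mathrm{St};\Z)\simeq H_*\big(\Theta\times(D\wr\Sy_\infty);\Z\big).\]
\end{thi}

The second applies to the targets of the Johnson homomorphisms, among other coefficients. It involves the stable derived functors $L^{st}_tT=\operatorname{colim}_kL_{t+k}T(\Z,k)$ of Dold and Puppe \cite{DP}.

\begin{thi}\label{i-dp}
Let $T$ be a polynomial functor of degree at most $d$ from free abelian groups of finite rank to abelian groups, with $T(0)=0$. Put $H=(F_m)_{ab}$. For $m\geq2(i+d)+5$,
\[H_i\big(\Aut(F_m);\Hom(H,T(H))\big)\simeq\bigoplus_{s+t=i}H_s(\Sy_\infty;L^{st}_tT).\]
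\end{thi}

\subsubsection*{Hodge decomposition}

Let $\gr$ be the category of free groups of finite rank. Let $\bE$ be its subcategory of surjections, and $\bM$ its subcategory of injections onto free factors. A functor $B:\bE^{op}\times\bM\to\Ab$, in particular any functor on $\gr^{op}\times\gr$, has a stable homology
\[H^{st}_*(B)=\operatorname*{colim}_nH_*\big(\Aut(F_n);B(F_n,F_n)\big).\]
Write $\ab$ for the abelianization functor and $\Z_\epsilon$ for the sign representation. For $n\geq0$, and for a functor or complex of functors $G$ on $\gr$, put
\[\cQ_n=C_*(\Sy_\infty)\otimes\big(\ab^{\otimes n}\lo_{\Sy_n}\Z_\epsilon\big),\qquad W_G(D,K)=G(D)\otimes\Z[\Hom(K,D)].\]
Our main result is the following (Theorem~\ref{t-main}).

\begin{thi}
For every functor $B:\bE^{op}\times\bM\to\Ab$ there is a natural isomorphism
\[H^{st}_i(B)\simeq\bigoplus_{n\geq0}\Tor^{\bE^{op}\times\bM}_{i-n}(W_{\cQ_n},B).\]
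\end{thi}

For analytic coefficients, $\bE$ and $\bM$ can both be replaced by $\gr$ (Theorems~\ref{t-conj} and~\ref{t-an}).

\begin{thi}
Conjecture~7.2 of \cite{D} is true. If $B:\gr^{op}\times\gr\to\Ab$ is analytic in each variable, there is a natural isomorphism
\[H^{st}_i(B)\simeq\bigoplus_{n\geq0}\HH_{i-n}(\gr;B\otimes\cQ_n).\]
When $B$ takes values in $\Q$-vector spaces, $\cQ_n$ may be replaced by $\Lambda^n\ab$.
\end{thi}

Djament's Theorem~2.10 is the case where $B$ does not depend on its covariant variable. The last formula fails if analyticity is dropped in either variable (Remark~\ref{r-sharp}). One might also hope for a decomposition on all coefficient systems of finite degree in the sense of \cite{RWW}. Proposition~\ref{p-no} shows that, already in degree one and over $\Q$, no extension to that class is compatible with long exact sequences.

\subsubsection*{Organization of the article}

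Part~I deduces all the results from Theorems~\ref{t-dj}, \ref{t-fact} and~\ref{t-sus}. Part~II proves Theorem~\ref{t-sus}, which concerns polynomial functors. Part~III, which does not depend on Part~II, proves Theorem~\ref{t-fact}. It then derives Theorem~\ref{t-dj}, the form of Djament's results that we need.

\subsubsection*{Links with other work}

Polynomial coefficients of a single variance were treated by Djament and Vespa \cite{DV15}, Djament \cite{D} and Randal-Williams \cite{RW}. Further computations are due to Arone \cite{Ar} and Katada \cite{Ka}. For mixed variance, Kawazumi and Vespa \cite{KV} constructed stable classes with coefficients in rational tensor products of $H$ and its dual, and Lindell \cite{Li} computed these cohomology groups. He thereby confirmed the values predicted by the conditional Theorem~7.4 of \cite{D} for those coefficients. The conjecture itself is an integral statement about all analytic bifunctors, paired with an arbitrary functor, and we know of no proof of it in the literature. We do not improve the stable range, which we take from \cite{RWW}.

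Several of our tools have linear ancestors. The plan of passing first to a subcategory of monomorphisms, and only then using polynomiality, is that of \cite{DV10}. Theorem~\ref{t-sus} is an analogue of results of Suslin \cite[Appendix]{FFSS} and Scorichenko \cite{Sco}. The doubling argument of Section~\ref{s-fact} adapts one of Quillen \cite{Gr}. The bar resolution is used over $\gr$ in \cite{DV15}, and the passage through the homology of $F^d$ parallels the use of graphs with marked points in \cite{HW,RW,Li}.

\part{Stable homology}

\section{Notation and reminders}

\paragraph*{Categories of free groups}
Categories are replaced by skeleta when necessary. Let $\bS$ be the category with the same objects as $\gr$ whose morphisms $F\to F'$ are the pairs $(i,r)\in\bM(F,F')\times\bE(F',F)$ with $ri=\id$. Given such a pair, replace each element $t$ of a basis of a complement of $i(F)$ by $t\cdot ir(t)^{-1}$. This gives a complement contained in $\ker r$. Hence $\bS$ is the category $\mathbf S_c(\gr)$ of \cite{D}, and any two elements of $\bS(F,F_n)$ lie in the same $\Aut(F_n)$-orbit. We have functors
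\[\beta:\bS^{op}\to\gr,\quad(i,r)\mapsto r,\qquad\qquad\delta:\bS\to\bE^{op}\times\bM,\quad(i,r)\mapsto(r,i).\]

For a functor $Y$ on $\bS$ or on $\bM$, let $Y(F_\infty)$ be the colimit of the $Y(F_n)$ along the standard morphisms. For $Y:\bS\to\Ab$, put $H^{st}_*(Y)=H_*(\Aut_\infty;Y(F_\infty))$. Thus $H^{st}_*(B)=H^{st}_*(\delta^*B)$.

A functor on $\gr$, $\gr^{op}$ or $\gr^{op}\times\gr$ is \emph{polynomial of degree at most $d$} if its $(d+1)$-st cross effect for the free product vanishes. It is \emph{analytic} if it is a filtered colimit of polynomial functors. An analytic bifunctor is analytic in each variable.

\paragraph*{Functor homology}
Complexes are bounded below, and $\Tor$ and $\Ext$ of complexes mean hyperhomology and hypercohomology. We represent $\cQ_n$ by a complex whose terms are sums of copies of $\ab^{\otimes n}$. Let $X:\cC^{op}\to\Ab$ and $Y:\cC\to\Ab$. If one of them takes free values, then $X\lo_\cC Y$ is represented by the bar complex, whose term of degree $n$ is
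\[\bigoplus_{c_0\to\dots\to c_n}X(c_n)\otimes Y(c_0).\]
Every functor has a resolution by sums of representable functors $\Z[\cC(c,-)]$. To prove that one of our comparison maps of derived tensor products is a quasi-isomorphism, it therefore suffices to treat representable functors. The result then also holds for complexes.

The Hochschild homology $\HH_*(\gr;B)$ is the homology of the analogous complex with terms $\bigoplus_{A_0\to\dots\to A_n}B(A_n,A_0)$. We put $(B\otimes G)(D,K)=B(D,K)\otimes G(K)$.

\begin{lm}\label{l-hh}
If $G$ is a complex of functors on $\gr$ with free values, then $\Tor_*^{\gr^{op}\times\gr}(W_G,B)\simeq\HH_*(\gr;B\otimes G)$, naturally in $B$.
\end{lm}

\begin{proof}
Take the bar complex of $\Z[\Hom(-,D)]$ and $G\otimes\Z[\Hom(K,-)]$. As a functor of $(D,K)$, it is a projective resolution of $W_G$. Its tensor product with $B$ is the Hochschild complex of $B\otimes G$.
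\end{proof}

\section{Main results}

Consider the complexes
\[\cZ(A)=C_*\big(\Aut_\infty;\Z[\bS(A,F_\infty)]\big),\qquad\cQ(A)=C_*(A\wr\Sy_\infty),\]
where $A\wr\Sy_\infty=\bigcup_nA^n\rtimes\Sy_n$. They are functors on $\bS^{op}$ and on $\gr$ respectively. The first is the filtered colimit of the complexes of projectives $\cZ_m=C_*(\Aut(F_m);\Z[\bS(-,F_m)])$. It follows that $H^{st}_*(Y)=\Tor_*^\bS(\cZ,Y)$. Our starting point is the following form of \cite[Theorems~2.5 and~2.7]{D}; see Section~\ref{s-wr}.

\begin{thm}[Djament]\label{t-dj}
There are isomorphisms $\cZ\simeq\beta^*\cQ$ and $\cQ\simeq\bigoplus_n\cQ_n[n]$ in the derived categories of functors on $\bS^{op}$ and on $\gr$. In particular $H^{st}_*(Y)\simeq\Tor^\bS_*(\beta^*\cQ,Y)$, naturally in $Y:\bS\to\Ab$.
\end{thm}

The problem is thus to compute $\Tor$ over $\bS$. For a morphism $u:K\to D$ of $\gr$, put
\[\Phi_u(F)=\{(j,p)\in\bM(K,F)\times\bE(F,D)\mid pj=u\}.\]
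This is a functor on $\bS$, with $(i,r)$ acting by $(j,p)\mapsto(ij,pr)$. The key statement, proved in Section~\ref{s-fact}, is the following.

\begin{thm}\label{t-fact}
For every $u:K\to D$ and every $G:\gr\to\Ab$, the formula $g\otimes(j,p)\mapsto G(p)(g)$ induces a quasi-isomorphism
\[\beta^*G\lo_\bS\Z[\Phi_u]\longrightarrow G(D).\]
\end{thm}

The formula $g\mapsto g\otimes[\id]$ defines a morphism $\beta^*G\to\delta^*W_G$. It is natural because $ri=\id$.

\begin{cor}\label{c-comp}
For all $G:\gr\to\Ab$ and $B:\bE^{op}\times\bM\to\Ab$, the induced map
\[\Tor_*^\bS(\beta^*G,\delta^*B)\longrightarrow\Tor_*^{\bE^{op}\times\bM}(W_G,B)\]
is an isomorphism.
\end{cor}

\begin{proof}
We may take $B=\Z[\bE(-,D)\times\bM(K,-)]$. Then $\delta^*B=\bigoplus_{u:K\to D}\Z[\Phi_u]$, and the target is $W_G(D,K)=\bigoplus_uG(D)$ in degree $0$. The map is the sum of the maps of Theorem~\ref{t-fact}.
\end{proof}

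\begin{thm}\label{t-main}
For every $B:\bE^{op}\times\bM\to\Ab$ there is a natural isomorphism
\[H^{st}_i(B)\simeq\bigoplus_{n\geq0}\Tor^{\bE^{op}\times\bM}_{i-n}(W_{\cQ_n},B).\]
\end{thm}

\begin{proof}
Apply Theorem~\ref{t-dj} to $\delta^*B$, then Corollary~\ref{c-comp} to each complex $\cQ_n$.
\end{proof}

We say that the summand indexed by $n$ has \emph{weight} $n$. By construction, the connecting maps of short exact sequences of bifunctors preserve weights.

To state the case of a single variance, put $G^\sharp(D)=\bigoplus_{D'}G(D')$, where $D'$ runs over the finitely generated subgroups of $D$. A homomorphism $f$ acts through the surjections $D'\to f(D')$.

\begin{cor}
For arbitrary $X:\gr^{op}\to\Ab$ and $Y:\bM\to\Ab$,
\[H^{st}_i(X)\simeq\bigoplus_n\Tor^\gr_{i-n}(X,\cQ_n^\sharp),\qquad H^{st}_*(Y)\simeq H_*(\bM\times\Sy_\infty;Y).\]
\end{cor}

\begin{proof}
The constant functor $\Z$ is represented by the trivial group, both on $\bM$ and on $\bE^{op}$. So $\Tor^{\bE^{op}\times\bM}_*(W_G,-)$ takes the value $\Tor_*^\bE(X,G)$ on $X$, and the value $\Tor_*^\bM(G(1),Y)$ on $Y$. Since $\cQ(1)=C_*(\Sy_\infty)$, the second formula follows.

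The restriction of $\Z[\Hom(-,D)]$ to $\bE^{op}$ is the projective functor $\bigoplus_{D'}\Z[\bE(-,D')]$. Hence the left Kan extension along $\bE\to\gr$ is the exact functor $G\mapsto G^\sharp$, and $\Tor_*^\bE(X,G)\simeq\Tor_*^\gr(X,G^\sharp)$.
\end{proof}

For analytic coefficients we use the following result, proved in Section~\ref{s-sus}.

\begin{thm}\label{t-sus}
Let $X:\gr^{op}\to\Ab$ and $Y:\gr\to\Ab$.
\begin{enumerate}
\item If $Y$ is analytic, then $\Tor_*^\bM(X,Y)\to\Tor_*^\gr(X,Y)$ is an isomorphism.
\item If $X$ is analytic, then $\Tor_*^\bE(X,Y)\to\Tor_*^\gr(X,Y)$ is an isomorphism.
\end{enumerate}
\end{thm}

We recall the setting of the conjecture. The objects of $\mathbf F(\gr)$ are the morphisms $u:K\to D$ of $\gr$. A morphism $u\to u'$ is a pair $(f:K\to K',\,g:D'\to D)$ with $u=gu'f$. The functor $\nu:\bS\to\mathbf F(\gr)$ sends $F$ to $\id_F$. A functor $G$ on $\gr$ gives a contravariant functor $u\mapsto G(D)$ on $\mathbf F(\gr)$, and a bifunctor $B$ gives a covariant functor $u\mapsto B(D,K)$. We denote them again by $G$ and $B$.

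\begin{thm}[Conjecture~7.2 of \cite{D}]\label{t-conj}
Let $G:\gr\to\Ab$ be arbitrary, and let $B:\gr^{op}\times\gr\to\Ab$ be analytic in each variable. Then $\nu$ induces an isomorphism
\[\Tor_*^\bS(\nu^*G,\nu^*B)\xrightarrow{\ \simeq\ }\Tor_*^{\mathbf F(\gr)}(G,B).\]
\end{thm}

\begin{proof}
The category $\mathbf F(\gr)^{op}$ is the category of elements of $\Hom$. Shapiro's lemma therefore identifies the target with $\Tor_*^{\gr^{op}\times\gr}(W_G,B)$. The map becomes the isomorphism of Corollary~\ref{c-comp} followed by
\[\Tor_*^{\bE^{op}\times\bM}(W,B)\to\Tor_*^{\bE^{op}\times\gr}(W,B)\to\Tor_*^{\gr^{op}\times\gr}(W,B),\]
with $W=W_G$. We show that both arrows are bijective for every contravariant functor $W$ on $\gr^{op}\times\gr$.

We may take $W(D,K)=\Z[\Hom(D_0,D)\times\Hom(K,K_0)]$. Each of the three groups is then computed by a double bar complex. When the degree in the first category is fixed, the first arrow is a direct sum of maps
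\[\Z[\Hom(-,K_0)]\lo_\bM B(D,-)\to\Z[\Hom(-,K_0)]\lo_\gr B(D,-).\]
These are quasi-isomorphisms by Theorem~\ref{t-sus}(1). For the second arrow, fix the degree in the second category and apply Theorem~\ref{t-sus}(2) to the functors $B(-,K)$.
\end{proof}

\begin{thm}\label{t-an}
If $B:\gr^{op}\times\gr\to\Ab$ is analytic in each variable, there is a natural isomorphism
\[H_i^{st}(B)\simeq\bigoplus_{n\geq0}\HH_{i-n}(\gr;B\otimes\cQ_n).\]
If $B$ is polynomial of degree at most $d$ and $m\geq2(i+d)+3$, this group is $H_i(\Aut(F_m);B(F_m,F_m))$.
\end{thm}

\begin{proof}
The preceding proof allows us to replace $\bE^{op}\times\bM$ by $\gr^{op}\times\gr$ in Theorem~\ref{t-main}. Lemma~\ref{l-hh} then gives the formula.

If $B$ has degree at most $d$, then $B(-*\Z,-*\Z)$ is the direct sum of $B$ and a bifunctor of degree at most $d-1$. By induction, $\delta^*B$ is a coefficient system of degree at most $d$. For such systems, \cite[Theorem~5.4]{RWW} states that stabilization is bijective on $H_i$ when $m\geq2(i+d)+3$.
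\end{proof}

Rationally, $\cQ_n$ is quasi-isomorphic to $\Lambda^n\ab$. Take $B(D,K)=X(D)\otimes Y(K)$, with $X$ and $Y$ analytic and rational. We obtain
\[H^{st}_i(X\otimes Y)\simeq\bigoplus_n\Tor^\gr_{i-n}(X,Y\otimes\Lambda^n\ab),\]
so \cite[Theorem~7.4]{D} holds unconditionally.

\section{Cohomological variant}

In this section we view $W_G$ as a functor of $(K,D)\in\gr^{op}\times\gr$.

\begin{cor}
Let $B:\gr^{op}\times\gr\to\Ab$ be polynomial of degree at most $d$, and let $m\geq2(i+d)+5$. There is a natural isomorphism
\[H^i\big(\Aut(F_m);B(F_m,F_m)\big)\simeq\bigoplus_{n\geq0}\Ext^{i-n}_{\gr^{op}\times\gr}(W_{\cQ_n},B).\]
\end{cor}

\begin{proof}
Let $P(K,D)=C_*(\Aut(F_m);\Z[\Hom(K,F_m)\times\Hom(F_m,D)])$. This complex of projectives is the left Kan extension of $\cZ_m$, and $\Ext^*(P,B)$ is the cohomology in question. By adjunction, the composite $\cZ_m\to\cZ\simeq\beta^*\cQ\to\delta^*W_\cQ$ gives a morphism $P\to W_\cQ$ in the derived category. Let $N$ be its cone.

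By Theorem~\ref{t-an}, $\Tor_j(N,B')=0$ for $j\leq i+1$ and all $B'$ of degree at most $d$. Hence $\Ext^j(N,\Hom(B',\Q/\Z))=0$ in the same range. Embedding repeatedly in double duals gives a coresolution of $B$ by functors of this form. Therefore $\Ext^j(N,B)=0$ for $j\leq i+1$.
\end{proof}

\section{Computations of stable homology}\label{s-calc}

\paragraph*{Stabilizers}

\begin{proof}[Proof of Theorem~\ref{i-stab}]
Put $u=p|_K$. By Theorems~\ref{t-dj} and~\ref{t-fact}, $H^{st}_*(\Z[\Phi_u])\simeq H_*(D\wr\Sy_\infty)$. In degree $0$ this says that $\Aut_\infty$ is transitive on $\Phi_u(F_\infty)$. The group $\Theta$ acts freely on $\Phi_u$ by $(j,q)\mapsto(j\theta,q)$.

The intersection of two free factors is a free factor of each. So, for every $n\geq m$, $K$ is the smallest free factor of $F_n$ containing the $w_i$, and $\mathrm{St}$ preserves $K$. It follows that $\mathrm{St}$ is the stabilizer of the class of $(K\hookrightarrow F_m,\,p)$ in $\Phi_u(F_\infty)/\Theta$. By Shapiro's lemma,
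\[H_*(\mathrm{St})\simeq H^{st}_*(\Z[\Phi_u/\Theta])\simeq H_*\big(\beta^*\cQ\lo_\bS\Z[\Phi_u]\lo_\Theta\Z\big).\]
The quasi-isomorphism of Theorem~\ref{t-fact} is $\Theta$-invariant. The last complex is therefore quasi-isomorphic to $\cQ(D)\otimes C_*(\Theta)$.
\end{proof}

For example, take $D=1$ and the single word $[x_1,x_2]\cdots[x_{2g-1},x_{2g}]$. Then $\Theta$ is the mapping class group of a surface of genus $g$ with one boundary component. So the stable homology with coefficients in the group ring $\Z[F_n]$ contains the homology of each of these groups as a direct summand.

\paragraph*{Coefficients linear in the contravariant variable}

\begin{proof}[Proof of Theorem~\ref{i-dp}]
Put $\ab^\vee=\Hom(-,\Z)$. The bifunctor $\ab^\vee(D)\otimes T(\ab K)$ has degree at most $d+1$. By Theorem~\ref{t-an}, we must compute $\Tor_*^\gr(\ab^\vee,T\ab\otimes\cQ_n)$.

Let $P^k$ be Milnor's free simplicial group on the pointed simplicial set $\Delta^k/\partial\Delta^k$. It has finite rank in each degree and is trivial below degree $k$. Its realization is $\Omega S^{k+1}$, and its abelianization is $K(\Z,k)$. The reduced chains of $\Hom(F,P^k)$ form a complex of projective functors of $F$. Below degree $2k$, its only homology is $\ab^\vee(F)$, in degree $k$. Consequently, if $Y(1)=0$ and $k$ is large compared with $t$,
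\[\Tor_t^\gr(\ab^\vee,Y)\simeq\pi_{t+k}Y(P^k).\]
For $Y=T\ab$ this is $L_t^{st}T$. For $Y=T\ab\otimes\ab^{\otimes n}$ with $n\geq1$ it is zero, since $Y(P^k)$ has no homotopy below degree $2k$ by the Eilenberg--Zilber theorem.

Only weight $0$ remains, given by $C_*(\Sy_\infty)\otimes(\ab^\vee\lo_\gr T\ab)$. The formula follows because a complex of abelian groups is quasi-isomorphic to its homology.
\end{proof}

For $T=\Lambda^2$, the coefficient module is the abelianization of $\mathrm{IA}_m$. It is classical that $L_t^{st}\Lambda^2$ is $\Z/2$ for odd $t>0$ and zero otherwise. Thus, for $m\geq2i+9$,
\[H_i\big(\Aut(F_m);(\mathrm{IA}_m)_{ab}\big)\simeq\bigoplus_{j\geq0}H_{i-2j-1}(\Sy_\infty;\Z/2).\]

\paragraph*{Limits of the decomposition}

\begin{rem}\label{r-sharp}
Let $B(D,K)$ be $\Z[K]$ or $\Z[\Hom(D,\Z)]$. These bifunctors are representable, and the right-hand side of Theorem~\ref{t-an} is $\Z$ in degree $0$. However $H_0^{st}(B)$ has infinite rank. Indeed, the elements $x_1^n$ with $n\geq0$ lie in distinct orbits, as do homomorphisms to $\Z$ with distinct images.
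\end{rem}

The coefficient systems of \cite{RWW} are functors on a category $\mathcal G$, whose morphisms are those of $\bM$ together with a chosen free complement. Projecting away from the complement defines a functor $\mathcal G\to\bS$.

\begin{pr}\label{p-no}
There is an exact sequence $0\to\Q\to P\to\ab^\vee\otimes\Q\to0$ of functors on $\mathcal G$, of degree at most one, whose connecting map sends a class of weight $1$ to a nonzero class of weight $0$. Hence the Hodge decomposition has no extension to all coefficient systems of finite degree that is compatible with connecting maps.
\end{pr}

\begin{proof}
Let $H=F_{ab}$, and let $I(F)$ be the augmentation ideal of $\Z[F]$. The $\Z[H]$-module $\Z[H]\otimes_{\Z[F]}I(F)$ is free of finite rank. Let $\tau(F)$ be the set of generators of its top exterior power, up to sign. The units of $\Z[H]$ are $\pm H$, so $\tau(F)$ is an $H$-torsor.

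The exterior product gives natural and associative identifications $\tau(F*F')=\tau(F)\times\tau(F')$. A morphism $F\to F''$ of $\mathcal G$ thus yields an affine projection $\tau(F'')\to\tau(F)$. Let $P(F)$ be the space of affine maps $\tau(F)\to\Q$. Taking linear parts gives the exact sequence.

The automorphism $g:x_2\mapsto x_1x_2x_1^{-1}$ acts trivially on $H$. Its Fox Jacobian has determinant $x_1$, so it translates $\tau(F)$ by $x_1$. The connecting map therefore sends the cycle $[g]\otimes x_1^*$ to $\pm1\in H_0^{st}(\Q)$, which has weight $0$. Finally $H_1^{st}(\ab^\vee\otimes\Q)$ has pure weight $1$, since its summand of weight $0$ is $\Tor_1^\gr(\ab^\vee\otimes\Q,\Z)=0$.
\end{proof}

The cocycle behind this extension is the determinant of the Magnus representation, which goes back to Morita.

\part{Homology of polynomial functors}

\section{A vanishing criterion}

Call $N:\bM\to\Ab$ \emph{stably zero} if $N(F_\infty)=0$. Equivalently, every element of every $N(F)$ maps to zero in $N(F*F_m)$ for large $m$.

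\begin{lm}\label{l-zero}
If $N$ is stably zero, then $\Tor_*^\bM(X,N)=0$ for every $X:\gr^{op}\to\Ab$.
\end{lm}

\begin{proof}
We may take $X=\Z[\Hom(-,D)]$. The bar complex then computes the homology, with coefficients in $N$, of the category of pairs $(F,f:F\to D)$ and morphisms of $\bM$ over $D$.

Let $t_m$ be the endofunctor sending $(F,f)$ to $F*F_m$, with $f$ extended trivially on $F_m$. The inclusions form a natural transformation $\eta:\id\to t_m$. It gives a homotopy between the identity of the bar complex and the chain map
\[[c_0\to\dots\to c_n]\otimes y\longmapsto[t_mc_0\to\dots\to t_mc_n]\otimes N(\eta)(y).\]
A given cycle involves finitely many elements $y$, so this map kills it for large $m$.
\end{proof}

\section{Homological comparison of $\bM$, $\bE$ and $\gr$}\label{s-sus}

Call a complex $Y$ of functors on $\gr$ \emph{good} if $X\lo_\bM Y\to X\lo_\gr Y$ is a quasi-isomorphism for every $X:\gr^{op}\to\Ab$. Goodness is preserved by quasi-isomorphisms, shifts and cones, and by sums and filtered colimits of functors. A complex is good if all its terms are good, or if all its homology functors are good. Constant functors are good, because the trivial group represents $\Z$ in both categories.

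\begin{pr}\label{p-bar}
For every $d\geq1$, the unnormalized bar complex $C(F)=C_*(F^d)$ of the direct product $F^d$ is good.
\end{pr}

\begin{proof}
We have $C_n(F)=\Z[\Hom(F_{nd},F)]$. The face maps omit or multiply entries, so they are induced by homomorphisms $F_{(n-1)d}\to F_{nd}$ that belong to $\bM$. Thus $C'_n(F)=\Z[\bM(F_{nd},F)]$ defines a subcomplex of $C|_\bM$, made of projective functors on $\bM$. The composite
\[X\lo_\bM C'\to X\lo_\bM C\to X\lo_\gr C\]
is the identity of the complex $X(F_{\bullet d})$. By Lemma~\ref{l-zero}, it suffices to prove that the homology of $C/C'$ is stably zero. In other words, we must show that $C'(F_\infty)\to C(F_\infty)$ is a quasi-isomorphism.

Put $\Pi=F_\infty^d$. Call $(g_0,\dots,g_n)\in\Pi^{n+1}$ \emph{generic} if the family of the $nd$ coordinates of the $g_{k-1}^{-1}g_k$ is part of a basis of some $F_m$. Generic tuples span a subcomplex $R$ of the standard resolution of $\Z$ over $\Z[\Pi]$. Its terms are free $\Z[\Pi]$-modules, and $R_\Pi=C'(F_\infty)$. It remains to see that $R$ is itself a resolution of $\Z$.

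Take a cycle of the augmented complex. Choose $m$ such that all its tuples have entries in $F_m^d$, and such that each of the corresponding families is part of a basis of $F_m$. Put $z=(x_{m+1},\dots,x_{m+d})$. The coordinates of $g_n^{-1}z$ have the form $w_sx_{m+s}$ with $w_s\in F_m$. They complete any basis of $F_m$ to a basis of $F_{m+d}$. Appending $z$ to each tuple therefore gives a chain of $R$, whose boundary is the given cycle up to sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-sus}]
(1) It suffices to show, by induction on $d$, that functors of degree at most $d$ are good. The case $d=0$ was noted above. For $d\geq1$, the K\"unneth formula shows that $H_k(F^d)$ is a sum of $\binom dk$ copies of $\ab(F)^{\otimes k}$. For $k<d$ these functors are good by induction. Proposition~\ref{p-bar} then shows that the remaining homology functor, $\ab^{\otimes d}$, is good.

We now use the standard description of the polynomial filtration on $\gr$ \cite{DV15,DPV}. Let $\mathrm{cr}_d$ be the $d$-th cross effect evaluated at $(\Z,\dots,\Z)$. It is an exact functor from functors of degree at most $d$ to $\Z[\Sy_d]$-modules, and its kernel consists of the functors of degree less than $d$. Its left adjoint is $V\mapsto\ab^{\otimes d}\otimes_{\Sy_d}V$, and the unit of the adjunction is an isomorphism.

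Given $Y$ of degree at most $d$, choose a free resolution $V_\bullet$ of $\mathrm{cr}_dY$. The complex $\ab^{\otimes d}\otimes_{\Sy_d}V_\bullet$ is good, since its terms are sums of copies of $\ab^{\otimes d}$. Its map to $Y$ becomes a quasi-isomorphism after applying $\mathrm{cr}_d$. The homology functors of the cone thus have degree less than $d$. So the cone is good, and hence so is $Y$.

(2) Consider the maps
\[\Tor_*^\bS(\beta^*Y,\beta^*X)\to\Tor_*^\bE(X,Y)\to\Tor_*^\gr(X,Y).\]
The first is bijective for every functor $X$ on $\bE^{op}$. Indeed, for $X=\Z[\bE(-,D)]$ this is Theorem~\ref{t-fact} with $u:1\to D$. By \cite[Theorem~2.3]{D}, the composite is bijective when $X$ is analytic on $\gr^{op}$ and $Y$ is arbitrary. Hence so is the second map.
\end{proof}

\part{Homotopy of small categories}

\section{The acyclic category $\Fa(u)$}\label{s-fact}

Fix $u:K\to D$, and let $\Fa(u)$ be the category of elements of $\Phi_u$. Its objects are triples $(F,j,p)$. A morphism $(F,j,p)\to(F',j',p')$ is a pair $(i,r)\in\bS(F,F')$ with $j'=ij$ and $p'=pr$. It follows that $rj'=j$ and $p'i=p$. So both $i$ and $r$ are maps under $K$ and over $D$.

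\begin{pr}\label{p-acyc}
The nerve of $\Fa(u)$ has the integral homology of a point.
\end{pr}

\begin{proof}
The category is nonempty, as it contains $K*D$ with the map $(u,\id)$ to $D$. Define
\[\mu\big((F,j,p),(F',j',p')\big)=\big(F*_KF',\,j,\,(p,p')\big).\]
If $F=j(K)*T$ and $F'=j'(K)*T'$, the amalgam is $K*T*T'$. So this is again an object of $\Fa(u)$. On morphisms, $\mu$ amalgamates both the injections and the retractions. An amalgam of two injections onto free factors is again such an injection, with complement the free product of the two complements. Thus $\mu$ is a functor. It is associative and commutative up to natural isomorphism.

Since $T'$ is free and $p$ is onto, there is $\varphi:F'\to F$ with $\varphi j'=j$ and $p\varphi=p'$. The inclusion of $F$ and the retraction $(\id,\varphi)$ form a morphism $F\to\mu(F,F')$. By symmetry there is also a morphism $F'\to\mu(F,F')$. Hence $\Fa(u)$ is connected.

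When the two objects are equal, we can take $\varphi=\id$. We obtain a morphism $(\iota_1,\nabla):F\to\mu(F,F)$, given by the first inclusion and the fold map. It is natural in $F$, because
\[(i*_Ki)\,\iota_1=\iota_1\,i\qquad\text{and}\qquad\nabla\,(r*_Kr)=r\,\nabla.\]
So $F\mapsto\mu(F,F)$ induces the identity in homology.

Let $n\geq1$, and suppose that the reduced homology of $\Fa(u)$ vanishes below degree $n$. Put $V=H_n(\Fa(u))$. Let $e$ be the endomorphism of $V$ induced by $\mu(-,c)$. By connectedness it does not depend on the object $c$, so associativity gives $e^2=e$.

The K\"unneth formula gives $H_n(\Fa(u)\times\Fa(u))=V\oplus V$. The diagonal induces $v\mapsto(v,v)$, and by commutativity $\mu$ induces $(v,v')\mapsto ev+ev'$. The preceding paragraph now yields $2e=\id$. Thus $e$ is an invertible idempotent, so $e=\id$. Then $2\,\id=\id$, and $V=0$. The result follows by induction on $n$.
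\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-fact}]
We may take $G=\Z[\Hom(A,-)]$. The bar complex of $\beta^*G$ and $\Z[\Phi_u]$ is then the chain complex of a category. Its objects are the $(F,j,p,a)$ with $(F,j,p)\in\Fa(u)$ and $a:A\to F$. Its morphisms $(F,j,p,a)\to(F',j',p',a')$ are the morphisms $(i,r)$ of $\Fa(u)$ with $ra'=a$.

The homomorphism $v=pa$ is unchanged along morphisms. The category is therefore a disjoint union of subcategories $\Fa(u,v)$, indexed by $v\in\Hom(A,D)$. The map to $G(D)$ is the sum of their augmentations, so we must show that each $\Fa(u,v)$ has the homology of a point.

Let $U:\Fa(u,v)\to\Fa(u)$ forget $a$. Define $L$ in the other direction by
\[L(F,j,p)=\big(F*A,\,j,\,(p,v),\,A\hookrightarrow F*A\big),\qquad L(i,r)=(i*\id,\,r*\id).\]
In particular $\Fa(u,v)$ is nonempty. The inclusion $F\to F*A$ and the retraction $(\id,a):F*A\to F$ form a morphism $(F,j,p,a)\to LU(F,j,p,a)$, since $p\circ(\id,a)=(p,v)$. This morphism is natural. For the injections this is clear, and for the retractions it is the identity
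\[r\circ(\id,a')=(r,a)=(\id,a)\circ(r*\id).\]
The identity of $\widetilde H_*(\Fa(u,v))$ thus factors through $\widetilde H_*(\Fa(u))$, which is zero by Proposition~\ref{p-acyc}.
\end{proof}

\section{The complex $\cZ$ and wreath products}\label{s-wr}

In \cite{D}, the naturality of Theorem~2.5 is checked in the homotopy category. We use it for complexes of functors, so we give a strictly natural comparison here. From \cite[Proposition~2.1 and Theorem~2.5]{D} and \cite{Gal} we need only an abstract isomorphism, for each $A\in\gr$ separately:
\begin{equation}\label{e-pt}
H_*(\cZ(A))\simeq H_*(\mathrm B\Sy_\infty\times\Omega^\infty\Sigma^\infty\mathrm BA).
\end{equation}

\begin{lm}\label{l-split}
We have $\cQ\simeq\bigoplus_n\cQ_n[n]$ in the derived category of functors on $\gr$. In particular $A\mapsto H_q(A\wr\Sy_\infty)$ has degree at most $q$ and finitely generated values.
\end{lm}

\begin{proof}
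The normalized bar complex has a natural quasi-isomorphism $C_*(A)\to\Z\oplus\ab(A)[1]$. The shuffle map $C_*(A)^{\otimes m}\to C_*(A^m)$ is $\Sy_m$-equivariant and compatible with stabilization. So $\cQ$ is quasi-isomorphic to the derived $\Sy_\infty$-coinvariants of
\[\operatorname*{colim}_m(\Z\oplus\ab[1])^{\otimes m}=\bigoplus_n\mathrm{Ind}_{\Sy_n\times\Sy_{>n}}^{\Sy_\infty}(\ab[1])^{\otimes n}.\]
Here $\Sy_{>n}\simeq\Sy_\infty$ is the subgroup fixing $1,\dots,n$, and it acts trivially. Shapiro's lemma gives the splitting. Finite generation follows from that of the groups $H_q(\Sy_\infty)$.
\end{proof}

Let $\Gamma_n(A)$ be the group of automorphisms $g$ of $A*F_n$ that fix $A$ pointwise and satisfy $\pi g=\pi$, where $\pi$ is the projection onto $A$. Put $\Gamma(A)=\bigcup_n\Gamma_n(A)$. Base change makes $\Gamma$ a functor on $\gr$. Permuting the letters $x_k$ and conjugating them by elements of $A$ gives a natural inclusion $A\wr\Sy_\infty\subset\Gamma(A)$.

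An injection of the set of letters into itself induces an endomorphism of $\Gamma(A)$, which we call a \emph{renumbering}. On each $\Gamma_n(A)$ it agrees with conjugation by a permutation. It therefore induces the identity in homology.

The complex $\cZ(A)$ is the chain complex of the action groupoid $\mathcal R(A)$ of $\Aut_\infty$ on $\bS(A,F_\infty)$. This groupoid is connected, and its vertex groups are isomorphic to $\Gamma(A)$.

\begin{lm}\label{l-wr}
The inclusion $A\wr\Sy_\infty\to\Gamma(A)$ is a homology isomorphism.
\end{lm}

\begin{proof}
By the Barratt--Priddy--Quillen--Segal theorem \cite{Seg}, the map $\mathrm B(A\wr\Sy_\infty)\to\Omega_0^\infty\Sigma^\infty(\mathrm BA_+)$ is a homology equivalence. By \eqref{e-pt}, the two groups therefore have abstractly isomorphic homology, finitely generated in each degree. So it suffices to show that the inclusion is split injective in homology.

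Consider $\mathrm BA\vee\bigvee_nS^1$ as a retractive space over $\mathrm BA$. Both spaces are aspherical, so its space of self-equivalences is equivalent to $\Gamma_n(A)$. This gives a map from $\mathrm B\Gamma(A)$ to the base component of Waldhausen's $K$-theory $\mathsf A(\mathrm BA)$.

This retractive space is the fibrewise suspension of $\mathrm BA\sqcup\{1,\dots,n\}$, whose self-equivalences give the subgroup $A\wr\Sy_n$. Suspension acts as $-1$ on $\mathsf A(\mathrm BA)$ \cite[\S1.6]{W85}. Up to this sign, the restriction of our map to $\mathrm B(A\wr\Sy_\infty)$ is thus the homology equivalence above, followed by the unit $\Omega^\infty\Sigma^\infty(\mathrm BA_+)\to\mathsf A(\mathrm BA)$. The unit has a retraction up to homotopy \cite{W79}, which gives the splitting.
\end{proof}

For $(i,r)\in\bS(A,F_\infty)$, let $\theta_r$ be the automorphism of $A*F_\infty$ that fixes $A$ and sends $x_k$ to $x_k\,r(x_k)$. It fixes almost all letters, and $\pi\theta_r=(\id,r)$. Define a functor $c_A:\mathcal R(A)\to\Gamma(A)$ by
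\[\big(g:(i,r)\to(gi,rg^{-1})\big)\longmapsto\theta_{rg^{-1}}\circ(\id_A*g)\circ\theta_r^{-1}.\]
Base change along $\rho:A\to A'$ takes $\theta_r$ to $\theta_{\rho r}$. Hence $c_A$ is strictly natural in $A\in\bS^{op}$.

\begin{lm}\label{l-c}
The functor $c_A$ is a homology isomorphism.
\end{lm}

\begin{proof}
For $T\in\gr$ with an ordered basis, let $\sigma_T:\Gamma(A*T)\to\Gamma(A)$ be the inclusion obtained by regarding that basis as the first letters. Let $a_1,\dots,a_k$ be a basis of $A$. On the vertex group of the standard object, $c_A$ is
\[c=\sigma_{F_k}\circ\Gamma(h),\qquad\text{where }h:A\to A*F_k,\quad h(a_j)=x_ja_j.\]
We show that $c$ induces the identity of $N(A)=H_q(\Gamma(A))$, by an alternating sum in the manner of Scorichenko. By Lemmas~\ref{l-split} and~\ref{l-wr}, the functor $N$ has degree at most $q$.

Let $T$ be free on letters $y_{t,j}$, with $0\leq t\leq q$ and $1\leq j\leq k$. For $I\subset\{0,\dots,q\}$, define $h_I:A\to A*T$ by
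\[h_I(a_j)=\Big(\prod_{t\in I}y_{t,j}\Big)a_j,\]
the product being taken in increasing order. Then $h_I=(\id*e_I)\circ h_{\{0,\dots,q\}}$, where $e_I$ kills the letters with $t\notin I$ and fixes the others. The bound on the degree gives $\sum_I(-1)^{|I|}N(\id*e_I)=0$. Hence
\[\sum_I(-1)^{|I|}(\sigma_T)_*N(h_I)=0.\]
The map $\sigma_T\Gamma(h_\varnothing)$ is a renumbering. For $I\neq\varnothing$, we have $h_I=(\id*\varphi)\circ h_{\{0\}}$ for some $\varphi\in\Aut(T)$. So $\sigma_T\Gamma(h_I)$ is conjugate in $\Gamma(A)$ to $\sigma_T\Gamma(h_{\{0\}})$, which is $c$ followed by a renumbering. Since $\sum_{I\neq\varnothing}(-1)^{|I|}=-1$, the relation reads $\id-c_*=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-dj}]
By Lemmas~\ref{l-c} and~\ref{l-wr}, the natural maps $\cZ(A)\to C_*(\Gamma(A))\leftarrow\cQ(A)$ are quasi-isomorphisms. The splitting of $\cQ$ is Lemma~\ref{l-split}.
\end{proof}

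\begin{thebibliography}{99}

\bibitem{Ar} G. Arone, \emph{Polynomial functors from free groups to a stable $\infty$-category}, arXiv:2504.04114.

\bibitem{D} A. Djament, \emph{D\'ecomposition de Hodge pour l'homologie stable des groupes d'automorphismes des groupes libres}, Compos. Math. 155 (2019); arXiv:1510.03546.

\bibitem{DPV} A. Djament, T. Pirashvili and C. Vespa, \emph{Cohomologie des foncteurs polynomiaux sur les groupes libres}, Doc. Math. 21 (2016), 205--222.

\bibitem{DV10} A. Djament and C. Vespa, \emph{Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 395--459.

\bibitem{DV15} A. Djament and C. Vespa, \emph{Sur l'homologie des groupes d'automorphismes des groupes libres \`a coefficients polynomiaux}, Comment. Math. Helv. 90 (2015), 33--58.

\bibitem{DP} A. Dold and D. Puppe, \emph{Homologie nicht-additiver Funktoren. Anwendungen}, Ann. Inst. Fourier 11 (1961), 201--312.

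\bibitem{FFSS} V. Franjou, E. Friedlander, A. Scorichenko and A. Suslin, \emph{General linear and functor cohomology over finite fields}, Ann. of Math. 150 (1999), 663--728.

\bibitem{Gal} S. Galatius, \emph{Stable homology of automorphism groups of free groups}, Ann. of Math. 173 (2011), 705--768.

\bibitem{Gr} D. Grayson, \emph{Higher algebraic $K$-theory II (after Daniel Quillen)}, Lecture Notes in Math. 551 (1976), 217--240.

\bibitem{HW} A. Hatcher and N. Wahl, \emph{Stabilization for the automorphisms of free groups with boundaries}, Geom. Topol. 9 (2005), 1295--1336; erratum, 12 (2008), 639--641.

\bibitem{Ka} M. Katada, \emph{The stable homology of the automorphism groups of free groups with coefficients in the spaces of Jacobi diagrams}, arXiv:2612.11512.

\bibitem{KV} N. Kawazumi and C. Vespa, \emph{On the wheeled PROP of stable cohomology of $\Aut(F_n)$ with bivariant coefficients}, arXiv:2105.14497.

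\bibitem{Li} E. Lindell, \emph{Stable cohomology of $\Aut(F_n)$ with bivariant twisted coefficients}, arXiv:2212.11075.

\bibitem{RW} O. Randal-Williams, \emph{Cohomology of automorphism groups of free groups with twisted coefficients}, Selecta Math. 24 (2018), 1453--1478.

\bibitem{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017), 534--626.

\bibitem{Sco} A. Scorichenko, \emph{Stable $K$-theory and functor homology over a ring}, thesis, Evanston, 2000.

\bibitem{Seg} G. Segal, \emph{Categories and cohomology theories}, Topology 13 (1974), 293--312.

\bibitem{W79} F. Waldhausen, \emph{Algebraic $K$-theory of topological spaces II}, Lecture Notes in Math. 763 (1979), 356--394.

\bibitem{W85} F. Waldhausen, \emph{Algebraic $K$-theory of spaces}, Lecture Notes in Math. 1126 (1985), 318--419.

\end{thebibliography}
\end{document}
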